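\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PROB}{\mathbb{P}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\eps}{\varepsilon}
\newcommand{\wh}{\widehat}
\newcommand{\conv}{\mathrm{conv}}
\newcommand{\vol}{\mathrm{vol}}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Question}[Theorem]{Question}
\newtheorem{Assumption}[Theorem]{Assumption}
\numberwithin{equation}{section}

\begin{document}

\title{The accuracy edge of a convex class\\ and its shattering dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
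We study regression in a convex class when the distribution of the covariates is arbitrary and unknown and the noise may be heavy-tailed. For every convex class that contains the regression function and whose oscillation does not exceed the noise level, we determine the optimal tradeoff between accuracy and confidence up to constant factors. It is given by the fat-shattering dimension, with no logarithmic loss. The main step is geometric: for every convex class, the local entropy, maximized over probability measures, is equivalent to the fat-shattering dimension. This requires neither boundedness nor regularity, and it also determines the Koltchinskii--Pollard entropy of every convex class.
\end{abstract}

\section{Introduction}

In regression one observes $N$ independent copies of a pair $(X,Y)$, where $X$ has law $\mu$ on a measurable space $\X$ and $Y$ is real-valued. The aim is to predict $Y$ by a function from a given class $\F$. Suppose for now that
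\begin{equation}\label{eq:model}
Y=f_0(X)+W,\qquad f_0\in\F,\qquad \E(W|X)=0,\qquad \E(W^2|X)\le\sigma^2 .
\end{equation}
The excess risk of a function $f$ is then $\|f-f_0\|_{L_2(\mu)}^2$. A procedure has \emph{accuracy} $r$ with \emph{confidence} $1-\delta$ if its output is within distance $r$ of $f_0$ with probability at least $1-\delta$, for every admissible pair $(X,Y)$. Lugosi and Mendelson \cite{LM} call the best accuracy available at confidence $3/4$ the \emph{accuracy edge}.

Under a moment equivalence assumption on $\F$, their median-of-means tournament attains the optimal confidence at every accuracy above a level $r^*$ that involves Rademacher averages. Their lower bound $\lambda^*$ on the edge involves only local packing numbers and can be much smaller. They singled out the location of the edge as the main open problem. The later results that approach it for general classes provide the learner with the metric of $L_2(\mu)$, exactly or up to constants.

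Here the learner knows nothing about $\mu$, and every $\mu$ is admissible. The edge then depends on $\F$, $N$ and $\sigma$ alone, and one may hope to read it from the class. We show that this is possible whenever $\F$ is convex and the noise level is at least the oscillation of $\F$. If $v(t)$ is the fat-shattering dimension of $\F$ at scale $t$, the edge is equivalent to the solution of
\[
v(t)=Nt^2/\sigma^2 ,
\]
and a tournament attains the optimal confidence all the way down to it. In other words, for $r$ below a constant multiple of the oscillation, the sample complexity is of the order of
\begin{equation}\label{eq:sc}
\frac{\sigma^2}{r^2}\bigl(v(r)+\log(1/\delta)\bigr),
\end{equation}
up to absolute constants in front of the expression and in the argument of $v$. This is the counterpart, for regression, of the optimal bound $(\mathrm{VC}+\log(1/\delta))/\eps$ in classification \cite{Han}. An analogous formula holds for noise with only a moment of order $p\in(1,2)$.

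The result concerns the worst case over designs. It does not locate the edge for an individual $\mu$, nor for the excess risk under misspecification.

\subsection{Global entropy: the wrong parameter}\label{sec:wrong}

The usual route from shattering to learning passes through the entropy of the whole class. For a class bounded by one, the theorem of Mendelson and Vershynin \cite{MV} bounds the $L_2(\mu)$ entropy at scale $t$ by $Cv(ct)\log(2/t)$. A procedure that pays for this entropy needs $\log(1/r)$ times more data than the dimension term in \eqref{eq:sc}. The logarithm cannot be removed from the entropy bound, even for an interval of constant functions.

Nor can it be removed from the sample complexity of general classes. Let $\F$ consist of the indicators of the singletons in $\mathbb N$, so that $v(t)=1$ for $t\le1$. Let $\mu$ be uniform on $M\approx CN/\log N$ points and let the noise be standard Gaussian. There are $M$ targets at mutual squared distance $2/M$, with mutual Kullback--Leibler divergence $N/M$ between the laws of the samples. By Fano's inequality, the squared accuracy is at least of order $(\log N)/N$ rather than $1/N$.

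For a class that lies in a $d$-dimensional space the logarithm disappears, because a ball is covered by $C^d$ balls of half the radius. A convex class with $v(t)=d$ may well be infinite-dimensional, and may contain tall, narrow spikes like those in the last example. Our main geometric result is that its balls are nevertheless covered in the same way, at scales above a constant multiple of $t$, whatever the measure.

Section~\ref{sec:main} contains the definitions, the results and a comparison with earlier work. The procedure is described in Section~\ref{sec:tournament}, examples are given in Section~\ref{sec:examples}, and the proofs are in Section~\ref{sec:proofs}.

\section{The accuracy edge and the shattering dimension}\label{sec:main}

Throughout, $\F$ is a nonempty class of measurable real-valued functions on $\X$. Its \emph{oscillation} is
\[
\Delta=\sup\{|f(x)-g(x)|: f,g\in\F,\ x\in\X\}.
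\]
In the statistical statements we assume that $0<\Delta<\infty$, that points of $\X$ are measurable, and that the suprema and selections that appear are measurable. For a finite set $I\subset\X$, let $P_I$ denote restriction to $I$, so that $P_I\F\subset\R^I$.

\begin{Definition}
A finite set $I\subset\X$ is \emph{$t$-shattered} by $\F$ if there is $z\in\R^I$ with the following property: for every $J\subset I$, some $f\in\F$ satisfies $f\ge z+t$ on $J$ and $f\le z$ on $I\setminus J$. The \emph{shattering dimension} $v(t)$ is the supremum of the cardinalities of such sets.
\end{Definition}

If $\F$ is convex, $I$ is $t$-shattered exactly when $P_I\F$ contains a cube $z+[0,t]^I$. Indeed, one can prescribe the coordinates one at a time by taking convex combinations of two functions whose patterns differ only in that coordinate. The function $v$ is nonincreasing, it vanishes for $t>\Delta$, and $v(t)\ge1$ for $t<\Delta$.

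Fix $1\le q<\infty$. For a probability measure $\nu$, put
\[
B_\nu(h,R)=\{f\in\F:\|f-h\|_{L_q(\nu)}\le R\}.
\]
Let $\M_\nu(A,t)$ be the largest cardinality of a subset of $A$ that is $t$-separated, meaning that its mutual $L_q(\nu)$ distances are at least $t$. For $q=2$, and up to normalization, the noise-dependent part of the lower bound $\lambda^*$ of \cite{LM} is
\[
\lambda(\mu)=\inf\Bigl\{t>0:\ \sup_{h\in\F}\log\M_\mu\bigl(B_\mu(h,4t),t\bigr)\le Nt^2/\sigma^2\Bigr\}.
\]

\begin{Question}\label{qu}
Can a learner who does not know $\mu$ attain the accuracy $\sup_\mu\lambda(\mu)$, with optimal confidence? Is this quantity determined, up to constants, by the shattering dimension?
\end{Question}

Both answers are positive under the following assumption, which places no restriction on $\mu$.

\begin{Assumption}\label{ass}
The class $\F$ is convex, $\sigma\ge\Delta$, $1<p\le2$ and $q=p/(p-1)$. For some $f_0\in\F$,
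\[
\E\bigl(|Y-f_0(X)|^p\,\big|\,X\bigr)\le\sigma^p\quad\text{almost surely.}
\]
\end{Assumption}

Write $\eta(X)=\E(Y|X)$. We call $(X,Y)$ \emph{admissible} if Assumption~\ref{ass} holds with $f_0=\eta$. For $p=2$ this is the model \eqref{eq:model}. Define
\begin{equation}\label{eq:rho}
\rho_N=\inf\{t>0:\ v(t)\le N(t/\sigma)^q\}.
\end{equation}
The inequality in \eqref{eq:rho} holds for all $t>\rho_N$ and fails for all $t<\rho_N$. It follows that
\begin{equation}\label{eq:rho2}
\rho_N^q\le\inf_{t>0}\Bigl(t^q+\frac{\sigma^qv(t)}{N}\Bigr)\le2\rho_N^q .
\end{equation}

\begin{Theorem}\label{thm:upper}
There is a constant $C$, depending only on $p$, with the following property. For every $r>\rho_N$ there is a procedure that uses the sample and the values of $r$, $\sigma$ and $p$, and returns $\wh f\in\F$ such that, under Assumption~\ref{ass}, with probability at least $1-\exp(-N(r/\sigma)^q)$,
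\[
\|\wh f-f_0\|_{L_q(\mu)}\le C\bigl(r+\|\eta-f_0\|_{L_q(\mu)}\bigr).
\]
\end{Theorem}

Let $r(N,\delta)$ be the infimum of the $L_2(\mu)$ accuracies that some procedure attains with confidence $1-\delta$ for all admissible pairs. The procedure may be randomized, and its output need not belong to $\F$.

\begin{Theorem}\label{thm:minimax}
Let $\F$ be convex, $\sigma\ge\Delta$ and $1<p\le2$. For every $N\ge1$ and $0<\delta\le1/4$,
\[
r(N,\delta)\ \asymp\ \rho_N+\min\Bigl\{\Delta,\ \sigma\Bigl(\frac{\log(1/\delta)}{N}\Bigr)^{1/q}\Bigr\},
\]
with constants that depend only on $p$. The lower bound holds even if $\mu$ is revealed to the learner. For $p=2$ it holds even if the noise is Gaussian and independent of $X$.
\end{Theorem}

In particular, the accuracy edge is equivalent to $\rho_N$. The upper bound is a consequence of the next theorem, in which the class need not be bounded.

\begin{Theorem}\label{thm:local}
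Let $1\le q<\infty$. There are constants $c\in(0,1]$ and $C$, depending only on $q$, such that for every convex class $\F$, every probability measure $\nu$, every $h\in\F$ and all $R\ge t>0$,
\begin{equation}\label{eq:local}
\log\M_\nu\bigl(B_\nu(h,R),t\bigr)\le C\,v(ct)\log(2R/t).
\end{equation}
Conversely, $\sup_{\nu,h}\log\M_\nu(B_\nu(h,4t),t)\ge v(4t)/8$.
\end{Theorem}

Thus the local entropy of a convex class, maximized over measures, lies between $v(4t)/8$ and a constant multiple of $v(ct)$. For $q=2$ this gives $\sup_\mu\lambda(\mu)\asymp\rho_N$ and completes the answer to Question~\ref{qu}. The proof also identifies the uniform, or Koltchinskii--Pollard, entropy.

\begin{Theorem}\label{thm:global}
Let $1\le q<\infty$. There are constants $c,C>0$, depending only on $q$, such that for every convex class $\F$ and every $t>0$,
\[
c\sum_{j\ge0}v(C2^jt)\ \le\ \sup_\nu\log\M_\nu(\F,t)\ \le\ C\sum_{j\ge0}v(c2^jt).
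\]
\end{Theorem}

\subsection{State of the art}

When the metric is known, bounds in terms of local entropy go back to Le Cam and Birg\'e; see \cite{Bir}. Mendelson \cite{Men} obtained them for convex sub-Gaussian classes. Matching upper and lower bounds of this kind are given by Neykov \cite{Ney} for the Gaussian sequence model and by Prasadan and Neykov \cite{PN} for random design. Li and Neykov \cite{LN} study heavy-tailed and contaminated observations. Bartl and Mendelson \cite{BM} replace the Rademacher averages of \cite{LM} by Gaussian ones, given moment equivalence and an oracle for $L_2(\mu)$ distances. All these bounds are expressed through the geometry of a particular design.

For arbitrary designs, the shattering dimension was introduced by Kearns and Schapire \cite{KS}, and it characterizes learnability from noisy data \cite{ABCH,BLW}. The general quantitative bounds lose logarithmic factors. Procedures based on an empirical cover, such as those of Rakhlin, Sridharan and Tsybakov \cite{RST}, pay for global entropy. So does the heavy-tailed procedure of Mourtada, Va\v{s}kevi\v{c}ius and Zhivotovskiy \cite{MVZ} for linear classes. Those two papers also treat misspecified targets with leading constant one, which we do not. Linear regression with infinite-variance noise, under a fourth-moment assumption on the design, is studied in \cite{TLSJ}.

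The comparison of entropy and shattering is a problem of Talagrand \cite{Tal}. After \cite{MV}, Rudelson and Vershynin \cite{RV} removed the logarithm under a regularity condition: $v$ has to be controlled by a function that halves whenever the scale is multiplied by a fixed factor. That condition excludes classes whose dimension grows slowly, or stays constant over a long range of scales. Theorems~\ref{thm:local} and~\ref{thm:global} settle the comparison for all convex classes. To our knowledge, neither of them, nor the upper bound in \eqref{eq:sc}, was known.

Several ingredients of the proof are borrowed. Counting shattered boxes along a tree of splits is the method of \cite{MV,RV}, which extends Pajor's proof of the Sauer--Shelah lemma. Lemma~\ref{lem:volume} is a form of a theorem of Vershynin \cite{Ver}. The passage from a section to the whole body is the entropy extension argument of \cite{LMPT}. The new steps are a count over all scales at once (Proposition~\ref{prop:small}) and the choice of the section through a coordinate projection of maximal volume (Proposition~\ref{prop:max}).

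\section{The tournament}\label{sec:tournament}

The procedure is a selection by pairwise tests in the manner of Birg\'e \cite{Bir}. It is played on an empirical net, with a clipped test statistic in the spirit of Catoni \cite{Cat}.

If $r\ge\Delta$, any member of $\F$ satisfies the conclusion of Theorem~\ref{thm:upper}. We therefore fix $\rho_N<r<\Delta$ and set
\[
\tau=N(r/\sigma)^q,\qquad t=r/c,
\]
where $c$ is the constant of Theorem~\ref{thm:local}. Then $t\ge r$ and $\tau\ge v(r)\ge1$. For every $\nu$, every $h\in\F$ and every $R\ge t$,
\begin{equation}\label{eq:ent}
\log\M_\nu\bigl(B_\nu(h,R),t\bigr)\le C\tau\log(2R/t).
\end{equation}

\subsection{The referee}

Distances are measured by $\|u\|_N=(N^{-1}\sum_{i=1}^N|u(X_i)|^q)^{1/q}$. Because \eqref{eq:ent} holds for empirical measures, this referee is reliable down to the scale $t$, without any moment equivalence.

\begin{Proposition}\label{prop:referee}
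There is $\kappa_1=\kappa_1(p)$ such that, with probability at least $1-e^{-\tau}/2$, every $f\in\F$ satisfies
\[
\|f-f_0\|_{L_q(\mu)}\le\max\{\kappa_1t,\ 16\|f-f_0\|_N\}.
\]
\end{Proposition}

\subsection{The matches and the winner}

The players form a maximal $t$-separated subset $H$ of $\F$ with respect to $\|\cdot\|_N$. Let $\psi(y)=\max\{-1,\min\{y,1\}\}$ and $\gamma=8^{1-q}(2\sigma)^{-q}$. For $f,g\in H$ put $u=g-f$ and
\[
S(f,g)=\sum_{i=1}^N\psi\Bigl(\gamma\,\mathrm{sgn}(u(X_i))\,|u(X_i)|^{q-1}\Bigl(Y_i-\frac{f(X_i)+g(X_i)}2\Bigr)\Bigr).
\]
We say that $g$ \emph{beats} $f$ if $S(f,g)\ge0$. Since $S(g,f)=-S(f,g)$, at least one of any two players beats the other. The winner $\wh f$ is a minimizer over $H$ of
\[
D(f)=\max\{\|g-f\|_N:\ g\in H\text{ beats }f\}.
\]

\begin{Proposition}\label{prop:winner}
There is $\kappa_2=\kappa_2(p)$ such that, conditionally on $X_1,\dots,X_N$, with probability at least $1-e^{-\tau}/4$,
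\[
\|\wh f-f_0\|_N\le\kappa_2t+4\|\eta-f_0\|_N .
\]
\end{Proposition}

These two propositions imply Theorem~\ref{thm:upper}. The variable $Z=|\eta-f_0|^q(X)/\sigma^q$ lies in $[0,1]$, so $\E e^Z\le e^{2\E Z}$. By Markov's inequality,
\[
\|\eta-f_0\|_N^q\le2\|\eta-f_0\|_{L_q(\mu)}^q+3r^q
\]
except with probability $e^{-3\tau}\le e^{-\tau}/4$. The conclusion of the theorem holds on the intersection of the three events.

\section{Examples}\label{sec:examples}

\subsection{Isotonic regression on a partially ordered set}

Let $\X$ be a finite partially ordered set and let $\F$ be the class of order-preserving maps into $[0,1]$. Let $a_k$ be the largest size of a union of $k$ antichains, with $a_0=0$. Then
\[
v(t)=a_{\lfloor1/t\rfloor}.
\]
To see this, suppose that $P_I\F\supset z+[0,t]^I$. The levels $z$ must increase by at least $t$ along each step of a chain in $I$, so no chain has more than $1/t$ elements. Conversely, if no chain in $I$ has more than $1/t$ elements, let $z(x)$ be $t$ times the number of steps in the longest chain of $I$ that ends at $x$. Every point of $z+[0,t]^I$ is then order-preserving and extends to $\X$. Finally, a set has no chain of more than $k$ elements exactly when it is a union of $k$ antichains.

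Theorem~\ref{thm:minimax} and \eqref{eq:rho2} now give the following.

\begin{Corollary}
For $p=2$, $\sigma\ge1$ and every finite nonempty partially ordered set,
\[
r(N,\delta)^2\asymp\min_{k\ge0}\Bigl(\frac1{(k+1)^2}+\frac{\sigma^2a_k}{N}\Bigr)+\min\Bigl\{1,\frac{\sigma^2\log(1/\delta)}N\Bigr\},
\]
with absolute constants.
\end{Corollary}

The sequence $(a_k)$ can be nearly constant over long ranges, so the regularity condition of \cite{RV} need not hold.

\subsection{Restricted invertibility in a normed space}

Let $x_1,\dots,x_n$ be vectors in a normed space $E$, and let
\[
K=\{(\varphi(x_i))_{i=1}^n:\ \|\varphi\|_{E^*}\le1\}.
\]
By symmetry and duality, $I$ is $t$-shattered by $K$ exactly when $\|\sum_{i\in I}b_ix_i\|\ge(t/2)\sum_{i\in I}|b_i|$ for all scalars $b_i$. Theorem~\ref{thm:local}, applied to the uniform measure, gives the next statement.

\begin{Corollary}
Suppose that the Euclidean unit ball contains $e^m$ points of $K$ at mutual Euclidean distance at least $1/2$. Then there is a set $I$ with $|I|\ge cm$ such that, for all scalars $b_i$,
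\[
\Bigl\|\sum_{i\in I}b_ix_i\Bigr\|\ge\frac{c}{\sqrt n}\sum_{i\in I}|b_i| .
\]
Here $c>0$ is an absolute constant.
\end{Corollary}

If $E=\ell_2^d$ and $\sum_ix_i\otimes x_i$ is the identity, one may take $m\ge d\log2$. This recovers an $\ell_1$ form of the restricted invertibility principle of Bourgain and Tzafriri \cite{BT}.

\section{Proofs}\label{sec:proofs}

In Sections~\ref{sec:boxes}--\ref{sec:max} we regard vectors in $\R^n$ as functions on $[n]=\{1,\dots,n\}$. We write $\vol(P_JK)$ for the $|J|$-dimensional volume of $P_JK$. By convention, $\vol(P_\emptyset K)=1$ and the empty set is shattered. We use the Rogers--Shephard inequality \cite{RS} in the following form: if $K\subset\R^k$ is compact and convex, then
\begin{equation}\label{eq:RS}
\vol(K-K)\le4^k\vol(K).
\end{equation}

The plan is as follows. We first show that a convex set has small entropy if all its coordinate projections have small volume. We then show that an arbitrary symmetric convex set acquires this property once it is restricted to vanish on a suitable set of coordinates, and that the number of these coordinates is controlled by the shattering dimension.

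\subsection{Counting boxes}\label{sec:boxes}

A \emph{test} is a pair $(x,s)$ with $x\in[n]$ and $s\in\{0,1,2,\dots\}$. Let $T$ be a set of tests and let $K\subset\R^n$ be nonempty, compact and convex. A \emph{$T$-box} of $K$ is a set $J\subset[n]$ together with a product $\prod_{x\in J}Q_x\subset P_JK$, where each $Q_x$ has the form $[j2^s,(j+1)2^s]$ with $j\in\Z$ and $(x,s)\in T$. There is exactly one box with $J=\emptyset$. Let $\Sigma_T(K)$ be the number of $T$-boxes of $K$.

\begin{Lemma}\label{lem:split}
Let $A\subset\R^n$ be finite, $(x,s)\in T$ and $j\in\Z$. Suppose that
\[
A_-=\{f\in A:f(x)\le j2^s\}\quad\text{and}\quad A_+=\{f\in A:f(x)\ge(j+1)2^s\}
\]
are nonempty. Then $\Sigma_T(\conv A)\ge\Sigma_T(\conv A_-)+\Sigma_T(\conv A_+)$.
\end{Lemma}

\begin{proof}
Every box of $\conv A_-$ or of $\conv A_+$ is a box of $\conv A$. A box $Q$ that belongs to both cannot involve the coordinate $x$. For such a box, convexity shows that $Q\times[j2^s,(j+1)2^s]$ is a box of $\conv A$, and it belongs to neither of the two smaller sets. Distinct common boxes give distinct new boxes, which compensates for counting the common ones twice.
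\end{proof}

\begin{Lemma}\label{lem:volume}
If $K\subset\R^n$ is nonempty, compact and convex, then $\vol(K)\le\sum_J\vol(P_JK)$, where the sum is over the sets $J$ that are $1$-shattered by $K$.
\end{Lemma}

\begin{proof}
Take $T=[n]\times\{0\}$. A finite set $A\subset\Z^n$ with at least two points is nonconstant in some coordinate, so it splits as in Lemma~\ref{lem:split} with $A=A_-\cup A_+$. By induction, $\Sigma_T(\conv A)\ge|A|$.

By averaging, some translate $K'$ of $K$ contains at least $\vol(K)$ points of $\Z^n$. Hence $\vol(K)\le\Sigma_T(K')$. The boxes with a given $J$ are unit cubes with disjoint interiors. There are at most $\vol(P_JK)$ of them, and there are none unless $J$ is $1$-shattered.
\end{proof}

\subsection{Sets with small coordinate projections}

\begin{Proposition}\label{prop:small}
For every $1\le q<\infty$ there is $C_0=C_0(q)\ge1$ with the following property. Let $K\subset\R^n$ be nonempty, compact and convex, and suppose that $\vol(P_JK)\le e^V$ for every $J\subset[n]$. Then, for every probability measure $\nu$ on $[n]$,
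\[
\log\M_\nu(K,C_0)\le C_0(V+1).
\]
\end{Proposition}

\begin{proof}
Separation in $L_q$ implies separation in $L_{\lceil q\rceil}$, so we may assume that $q$ is an integer. Fix an integer $b$ with $2^b\ge2q+3$, and put $\theta=2b+1$ and $C_0=1600\theta+8q$. For all integers $s\ge0$,
\begin{equation}\label{eq:b}
2^{s+b}\ge(2q+1)s+3\qquad\text{and}\qquad2(s+b)+1\le\theta2^s .
\end{equation}
Let $A\subset K$ be $C_0$-separated and let $m=\log|A|$. We may assume that $m\ge8$. Put $\ell=\lfloor m/8\rfloor$, so that $\ell\ge m/16$.

\medskip
\noindent\emph{Step 1: choosing the tests.}
For each $s\ge0$, draw $\ell4^{qs}$ independent points $x$ from $\nu$ and form the tests $(x,s)$. Let $T$ be the resulting family. In Steps 1 and 2 its members are counted with multiplicity. Say that $(x,s)$ \emph{distinguishes} $f$ and $g$ if $|f(x)-g(x)|>\theta4^s$. Only finitely many levels $s$ can distinguish members of $A$.

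For every $y\ge0$,
\[
\sum_{s\ge0}4^{qs}\mathbf 1\{y>\theta4^s\}\ge(y/4\theta)^q-1 .
\]
This is trivial for $y\le\theta$. Otherwise, keep the largest $s$ that contributes. Consequently, for distinct $f,g\in A$, the number of tests that distinguish them is a sum of independent indicators with mean at least $\ell(400^q-1)\ge24m$. By Chernoff's bound, it is smaller than $12m$ with probability at most $e^{-3m}$. There are fewer than $e^{2m}$ pairs. We can therefore fix $T$ so that every two members of $A$ are distinguished by at least $12m$ tests.

\medskip
\noindent\emph{Step 2: every subset has a good split.}
Let $B\subset A$ with $|B|\ge2$. We claim that $B$ has a split as in Lemma~\ref{lem:split} for which
\begin{equation}\label{eq:good}
\sqrt{|B_-|}+\sqrt{|B_+|}\ge\sqrt{|B|}.
\end{equation}
Suppose not. Let $f,g$ be independent and uniformly distributed on $B$. Fix $(x,s)\in T$ and put $\xi=f(x)/2^s$. Choose an integer $a$ such that $\PROB(\xi\le a)\ge1/2$ and $\PROB(\xi\ge a-1)\ge1/2$. Write $\alpha_j=\PROB(\xi>j)$.

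If $j\ge a$ and $\alpha_{j+1}>0$, then both sides of the split at $j$ are nonempty. The failure of \eqref{eq:good} gives
\[
\sqrt{\alpha_{j+1}}<1-\sqrt{1-\alpha_j}\le\alpha_j .
\]
Since $\alpha_a\le1/2$, it follows that $\alpha_{a+i}\le2^{-2^i}$ for all $i\ge0$. In the same way, $\PROB(\xi<a-1-i)\le2^{-2^i}$. Hence
\[
\PROB\bigl(|f(x)-g(x)|>(2i+1)2^s\bigr)\le4\cdot2^{-2^i}.
\]
Take $i=s+b$. By \eqref{eq:b}, the test $(x,s)$ distinguishes $f$ and $g$ with probability at most $2^{-(2q+1)s-1}$. The expected number of distinguishing tests is therefore at most
\[
\sum_{s\ge0}\ell4^{qs}2^{-(2q+1)s-1}=\ell .
\]
On the other hand, $f\ne g$ with probability at least $1/2$, so by Step 1 this expectation is at least $6m>\ell$. This contradiction proves the claim.

By Lemma~\ref{lem:split}, \eqref{eq:good} and induction on $|B|$, we obtain $\Sigma_T(\conv B)\ge\sqrt{|B|}$ for every nonempty $B\subset A$. In particular,
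\begin{equation}\label{eq:many}
\Sigma_T(K)\ge e^{m/2}.
\end{equation}

\medskip
\noindent\emph{Step 3: there are few boxes.}
The coordinates and side lengths of a box are specified by a finite set $U\subset T$ of tests with distinct coordinates. The boxes with a given $U$ have disjoint interiors and volume $\pi(U)=\prod_{(x,s)\in U}2^s$. Their number is at most $e^V/\pi(U)$. Since this number is an integer, it is also at most $(e^V/\pi(U))^{2q+1}$. Summing over $U$,
\[
\Sigma_T(K)\le e^{(2q+1)V}\prod_{(x,s)\in T}\bigl(1+2^{-(2q+1)s}\bigr)\le\exp\bigl((2q+1)V+2\ell\bigr).
\]
As $2\ell\le m/4$, comparison with \eqref{eq:many} gives $m\le(8q+4)V$.
\end{proof}

\subsection{A projection of maximal volume}\label{sec:max}

Put $C_1=8C_0$. For a set $K\subset\R^n$, let $v_K$ be its shattering dimension. In the next statement, balls are taken in $K$.

\begin{Proposition}\label{prop:max}
Let $K\subset\R^n$ be nonempty, compact and convex, and let $L=K-K$. Let $I\subset[n]$ maximize $\vol(P_IL)$, and put $k=|I|$. Then:
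\begin{itemize}
\item[(a)] $k\le2v_K(1/64)$;
\item[(b)] for every $\nu$, every $h\in K$ and every $R\ge C_1$,
\[
\log\M_\nu\bigl(B_\nu(h,R),C_1\bigr)\le C(k+1)\log(2R/C_1),
\]
where $C$ depends only on $q$.
\end{itemize}
\end{Proposition}

\begin{proof}
Write $\omega=\vol(P_IL)$, and note that $\omega\ge1$.

(a) We may assume that $k\ge1$. By \eqref{eq:RS}, $\vol(P_IK)\ge4^{-k}\omega$. For every $J\subset I$ we have $\vol(P_JK)\le\vol(P_JL)\le\omega$. Apply Lemma~\ref{lem:volume} to $64P_IK$. With $w=v_K(1/64)$, it gives
\[
64^k4^{-k}\omega\le2^k64^w\omega .
\]
Thus $8^k\le64^w$, which is (a).

(b) Let $L_0=\{u\in L:P_Iu=0\}$, and let $J$ be disjoint from $I$. By convexity, $L\supset\frac12L+\frac12L_0$. Hence the fibre of $P_{I\cup J}L$ above each point of $\frac12P_IL$ contains a translate of $\frac12P_JL_0$. By maximality and Fubini's theorem,
\[
\omega\ge\vol(P_{I\cup J}L)\ge2^{-k}\omega\cdot\vol\bigl(P_J(\tfrac12L_0)\bigr).
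\]
If $J$ meets $I$, then $P_JL_0$ has volume zero. So every coordinate projection of $\frac12L_0$ has volume at most $2^k$, and Proposition~\ref{prop:small} gives
\begin{equation}\label{eq:section}
\log\M_\nu(\tfrac12L_0,C_0)\le C_0(k+1).
\end{equation}

Now let $A\subset B_\nu(h,R)$ be $C_1$-separated. Put
\[
L'=\{u\in L:\|u\|_{L_q(\nu)}\le R\},\qquad\eps=\frac{C_1}{8R}\le\frac18 .
\]
The set $P_IL'$ is compact, convex and symmetric, and has dimension at most $k$. It is therefore covered by $(3/\eps)^k$ translates of $\eps P_IL'$. Since $A-h\subset L'$, there is $A'\subset A$ with $|A'|\ge(\eps/3)^k|A|$ such that $P_I(A'-h)$ lies in one translate.

Fix $g\in A'$. For each $f\in A'$, choose $w_f\in2\eps L'$ with $P_Iw_f=P_I(f-g)$. Then $\|w_f\|_{L_q(\nu)}\le C_1/4$. Moreover, $f-g-w_f$ lies in $2L$ and vanishes on $I$, so it lies in $2L_0$. The points $(f-g-w_f)/4$ thus belong to $\frac12L_0$, and their mutual distances are at least $C_1/8=C_0$. By \eqref{eq:section},
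\[
\log|A|\le k\log(24R/C_1)+C_0(k+1).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:local}]
Rescale the class so that $t=C_1$, and take $c=1/(64C_1)$. If $v(1/64)=0$, then $\Delta\le1/64$ and the packing number is one. Suppose that $v(1/64)\ge1$, and let $A\subset B_\nu(h,R)$ be finite and $C_1$-separated.

The mean of an integrable function with values in a finite-dimensional space belongs to the convex hull of its range. Apply this to the vector of functions $|f-g|^q$, for $f,g\in A\cup\{h\}$. It shows that $\nu$ may be replaced by a finitely supported measure without changing any of these distances. Let $K$ be the restriction of $\conv(A\cup\{h\})$ to the support of that measure. Since $\F$ is convex, $v_K\le v$. Proposition~\ref{prop:max} now gives \eqref{eq:local}, because $k+1\le3v(1/64)$.

For the converse, let $I$ be $4t$-shattered with $|I|=w\ge1$, and let $\nu$ be uniform on $I$. By Hoeffding's inequality, the vertices of the cube at Hamming distance less than $w/4$ from a given vertex form a fraction at most $e^{-w/8}$ of all vertices. Hence there are at least $e^{w/8}$ vertices at mutual Hamming distance at least $w/4$. Their mutual $L_q(\nu)$ distances lie between $t$ and $4t$.
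\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:global}]
A maximal $2s$-separated set is a $2s$-cover. By Theorem~\ref{thm:local},
\begin{equation}\label{eq:iterate}
\log\M_\nu(\F,s)\le\log\M_\nu(\F,2s)+C'v(cs).
\end{equation}
If $\Delta<\infty$, iterating \eqref{eq:iterate} gives the upper bound. If $\Delta=\infty$, the sum is infinite.

For the lower bound it suffices to treat a polytope $K\subset\R^n$, since any finite lower estimate of the sum is witnessed by finitely many points and functions. Let $L=K-K$ and
\[
\Phi(s)=\max_J\log\vol\bigl(P_J(L/s)\bigr)\ge0,
\]
and let $k(s)$ be the cardinality of a maximizer. If $v_K(4C_1s)\ge1$, then some one-dimensional projection of $L/s$ has length greater than one, so $k(s)\ge1$. Combining Proposition~\ref{prop:max}(b) for $K/s$ with the converse part of Theorem~\ref{thm:local}, we get $v_K(4C_1s)\le C''k(s)$ for every $s>0$.

Using a maximizer at scale $s$ as a candidate at scale $s/2$ shows that $\Phi(s/2)\ge\Phi(s)+k(s)\log2$. Therefore
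\[
\Phi(s/2)\ge\frac{\log2}{C''}\sum_{j\ge0}v_K(4C_12^js).
\]
Take $s=16et$ and let $J$ attain $\Phi(s/2)$. We may assume that $J\ne\emptyset$. Let $\nu$ be uniform on $J$. A ball of radius $t$ in $L_q(\nu)$ lies in the corresponding $L_1(\nu)$ ball, whose volume is at most $(2et)^{|J|}$. Comparing volumes and using \eqref{eq:RS},
\[
\M_\nu(K,t)\ge\frac{\vol(P_JK)}{(2et)^{|J|}}\ge\frac{\vol(P_JL)}{(8et)^{|J|}}=e^{\Phi(s/2)}.\qedhere
\]
\end{proof}

\subsection{The tournament: proofs}

We return to the notation of Section~\ref{sec:tournament}.

\begin{proof}[Proof of Proposition~\ref{prop:referee}]
Put $R=\kappa_1t$, with $\kappa_1\ge32$. The class $G=\F-f_0$ is convex, contains $0$, and is bounded by $\sigma$. By homogeneity it suffices to bound the probability of the event $\mathcal E$ that some $u\in G$ satisfies $\|u\|_{L_q(\mu)}=R$ and $\|u\|_N\le R/16$.

Let $X_1',\dots,X_N'$ be an independent sample from $\mu$, with empirical norm $\|\cdot\|_N'$. For a fixed $u\in G$ of norm $R$, Chebyshev's inequality gives $R/2\le\|u\|_N'\le2R$ except with probability
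\[
\frac{4\sigma^q}{NR^q}\le\frac4{\kappa_1^q\tau}\le\frac12 .
\]
Hence $\PROB(\mathcal E)\le2\PROB(\mathcal E')$, where $\mathcal E'$ is the event that some $u\in G$ satisfies $\|u\|_N\le R/16$ and $R/2\le\|u\|_N'\le2R$.

Condition on the unordered pairs $\{X_i,X_i'\}$, and let $\nu$ be the empirical measure of all $2N$ points. By \eqref{eq:ent}, the set $\{u\in G:\|u\|_{L_q(\nu)}\le2R\}$ has a $t$-net in $G$ of cardinality at most $\exp(C\tau\log(4\kappa_1))$. An error of $t$ in $L_q(\nu)$ is at most $2t\le R/16$ in each of the two empirical norms. Thus, on $\mathcal E'$, some point $w$ of the net satisfies $\|w\|_N\le R/8$ and $\|w\|_N'\ge R/4$.

Put $a_i=|w(X_i)|^q$, $a_i'=|w(X_i')|^q$ and $\Lambda=\sum_i(a_i+a_i')$. The last two inequalities imply
\[
\Lambda\ge N(R/4)^q\qquad\text{and}\qquad\sum_i(a_i'-a_i)\ge\Lambda/3 .
\]
Under the conditioning, $\Lambda$ is fixed and the terms $a_i'-a_i$ have independent symmetric signs. Also, $\sum_i(a_i'-a_i)^2\le\sigma^q\Lambda$. By Hoeffding's inequality, the second inequality has probability at most $\exp(-\Lambda/18\sigma^q)$. The union bound gives
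\[
\PROB(\mathcal E')\le\exp\bigl(C\tau\log(4\kappa_1)-\tau(\kappa_1/4)^q/18\bigr).
\]
Since $\tau\ge1$, this is at most $e^{-\tau}/4$ when $\kappa_1$ is large enough.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:winner}]
All probabilities are conditional on $X_1,\dots,X_N$. Checking the cases $|y|\le1$ and $|y|>1$ separately, one finds that
\[
e^{\psi(y)}\le1+y+|y|^p\qquad(y\in\R).
\]
Let $f,g\in H$ and $u=g-f$. The conditional $L_p$ norm of $Y_i-(f+g)(X_i)/2$ is at most $\sigma+\Delta\le2\sigma$, and its mean is $(\eta-f-u/2)(X_i)$. We also have $(q-1)p=q$ and $\gamma^{p-1}(2\sigma)^p=1/8$. By independence and H\"older's inequality,
\[
\log\E e^{S(f,g)}\le\gamma N\Bigl(\|u\|_N^{q-1}\|\eta-f\|_N-\tfrac12\|u\|_N^q+\tfrac18\|u\|_N^q\Bigr).
\]
As $\gamma/8=(16\sigma)^{-q}$, it follows that whenever $\|g-f\|_N\ge4\|\eta-f\|_N$,
\begin{equation}\label{eq:match}
\PROB(g\text{ beats }f)\le\exp\bigl(-N(\|g-f\|_N/16\sigma)^q\bigr).
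\end{equation}

Choose $f_1\in H$ with $\|f_1-f_0\|_N\le t$. For a constant $\kappa\ge1$, put $R=\max\{\kappa t,4\|\eta-f_1\|_N\}$. Group the players $g$ with $\|g-f_1\|_N\ge R$ into the shells
\[
2^j\kappa t\le\|g-f_1\|_N<2^{j+1}\kappa t,\qquad j\ge0 .
\]
By \eqref{eq:ent} and \eqref{eq:match}, the probability that one of them beats $f_1$ is at most
\[
\sum_{j\ge0}\exp\bigl(C\tau\log(2^{j+2}\kappa)-\tau(2^j\kappa/16)^q\bigr).
\]
This is at most $e^{-\tau}/4$ for large $\kappa$. Outside that event, $D(\wh f)\le D(f_1)\le R$. One of $\wh f$ and $f_1$ beats the other, so $\|\wh f-f_1\|_N\le R$. Therefore
\[
\|\wh f-f_0\|_N\le R+t\le(\kappa+5)t+4\|\eta-f_0\|_N.\qedhere
\]
\end{proof}

\subsection{The optimal tradeoff: proof of Theorem~\ref{thm:minimax}}

The upper bound follows from Theorem~\ref{thm:upper}, from $q\ge2$, and from the fact that any member of $\F$ has accuracy $\Delta$.

The lower bound is the standard argument of Assouad and Le Cam; see \cite{Tsy}. For two laws with Hellinger affinity $\alpha$, the total variation distance is at most $\sqrt{1-\alpha^2}$, and the two error probabilities of any test add up to at least $\alpha^2/2$.

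For $0<s\le\sigma/4$, put $\beta=(2s/\sigma)^q\le1/4$. There are laws $Q_0,Q_1$ on $\R$ with means $0$ and $s$, central $p$-th moments at most $\sigma^p$, and affinity at least $1-\beta$. For $p=2$, take Gaussian laws of variance $\sigma^2$. In general, as in \cite{DLLO}, take
\[
Q_0=\delta_0,\qquad Q_1=(1-\beta)\delta_0+\beta\delta_{s/\beta}.
\]
A variable with law $Q_1$ has $L_p$ norm $\sigma/2$, and the affinity is $\sqrt{1-\beta}$.

Suppose that $P_I\F\supset z+[0,s]^I$, with $|I|=k\ge1$. Let $\mu$ be uniform on $I$. For $\omega\in\{0,1\}^I$, let $Y-z(x)$ have law $Q_{\omega(x)}$ given $X=x$. This is an admissible pair, with regression function $z+s\omega$ on $I$. Rounding the output of a procedure gives an estimate of $\omega$, and each wrong coordinate costs an error of at least $s/2$ at that point.

\medskip
\noindent\emph{The edge.}
Let $0<t<\rho_N$, so that $t\le\sigma$. There is a $t$-shattered set with $k\ge N(t/\sigma)^q$. Take $s=t/16$, so that $N\beta/k\le1/64$. For $\omega,\omega'$ that differ in one coordinate, the laws of the samples have affinity at least $(1-\beta/k)^N$. Their total variation distance is at most $\sqrt{2N\beta/k}<1/4$.

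For a uniformly random $\omega$, the expected fraction of wrong coordinates is therefore at least $3/8$. Hence this fraction is at least $1/8$ with probability at least $2/7$. For some $\omega$, the $L_1(\mu)$ error is thus at least $s/16$ with probability greater than $1/4$. This proves that $r(N,\delta)\ge\rho_N/256$.

\medskip
\noindent\emph{The confidence.}
Let $\delta\le1/16$ and
\[
0<s<\min\Bigl\{\frac\Delta4,\ \frac\sigma2\Bigl(\frac{\log(1/\delta)}{8N}\Bigr)^{1/q}\Bigr\}.
\]
Take for $I$ a single $s$-shattered point. The two laws of the sample have affinity at least $(1-\beta)^N\ge e^{-2N\beta}$. The two error probabilities therefore add up to at least $e^{-4N\beta}/2>\sqrt\delta/2\ge2\delta$. Thus $r(N,\delta)\ge s/2$.

For $1/16<\delta\le1/4$ the confidence term is at most a constant multiple of $\rho_N$. Indeed, $v(t)\ge1$ for $t<\Delta$, and so $\rho_N\ge\min\{\Delta,\sigma N^{-1/q}\}$. \qed

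\section*{Additional remarks}

Theorem~\ref{thm:local} also bounds the local Rademacher averages that enter the known estimates for arbitrary targets. Take $q=2$ and let $\nu$ be the empirical measure of any points $x_1,\dots,x_N$. The iteration in \eqref{eq:iterate}, performed inside a ball, gives
\[
\log\M_\nu\bigl(B_\nu(h,r),2^{-j}r\bigr)\le C\sum_{i=0}^jv(c2^{-i}r).
\]
Inserting this in Dudley's entropy bound and exchanging the order of summation, we obtain, for independent random signs $\eps_i$,
\[
\E\sup_{f\in B_\nu(h,r)}\Bigl|\frac1{\sqrt N}\sum_{i=1}^N\eps_i(f-h)(x_i)\Bigr|\le C\int_0^r\sqrt{v(t)}\,dt .
\]
This is a localized form, for convex classes, of the main estimate of \cite{RV}. When the integral is of the order of $r\sqrt{v(r)}$, the fixed point of these averages is at most a constant multiple of $\rho_N$.

The condition $\sigma\ge\Delta$ covers the usual setting in which the class and the target are bounded on the same scale. For smaller $\sigma$, Theorem~\ref{thm:upper} applies with $\Delta$ in place of $\sigma$, but the formula for the edge must change. For instance, if $\F=[0,1]^2$ on a two-point space and $\sigma=0$, a point of mass $1/N$ is missed with constant probability, and the edge is of order at least $N^{-1/2}$. We do not know a formula that is sharp for every convex class at low noise.

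Finally, the tournament is played on a net, and we make no claim about its computational cost.

\begin{thebibliography}{99}

\bibitem{ABCH} N.~Alon, S.~Ben-David, N.~Cesa-Bianchi and D.~Haussler. Scale-sensitive dimensions, uniform convergence, and learnability. \emph{J. ACM}, 44:615--631, 1997.

\bibitem{BM} D.~Bartl and S.~Mendelson. Do we really need the Rademacher complexities? arXiv:2502.15118, 2025.

\bibitem{BLW} P.~L. Bartlett, P.~M. Long and R.~C. Williamson. Fat-shattering and the learnability of real-valued functions. \emph{J. Comput. System Sci.}, 52:434--452, 1996.

\bibitem{Bir} L.~Birg\'e. Model selection via testing: an alternative to (penalized) maximum likelihood estimators. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.}, 42:273--325, 2006.

\bibitem{BT} J.~Bourgain and L.~Tzafriri. Invertibility of ``large'' submatrices with applications to the geometry of Banach spaces and harmonic analysis. \emph{Israel J. Math.}, 57:137--224, 1987.

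\bibitem{Cat} O.~Catoni. Challenging the empirical mean and empirical variance: a deviation study. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.}, 48:1148--1185, 2012.

\bibitem{DLLO} L.~Devroye, M.~Lerasle, G.~Lugosi and R.~I. Oliveira. Sub-Gaussian mean estimators. \emph{Ann. Statist.}, 44:2695--2725, 2016.

\bibitem{Han} S.~Hanneke. The optimal sample complexity of PAC learning. \emph{J. Mach. Learn. Res.}, 17(38):1--15, 2016.

\bibitem{KS} M.~J. Kearns and R.~E. Schapire. Efficient distribution-free learning of probabilistic concepts. \emph{J. Comput. System Sci.}, 48:464--497, 1994.

\bibitem{LN} Y.~Li and M.~Neykov. Minimaxity in robust nonparametric regression: from heavy-tailed to sub-Gaussian assumptions. arXiv:2611.17744, 2026.

\bibitem{LMPT} A.~E. Litvak, V.~D. Milman, A.~Pajor and N.~Tomczak-Jaegermann. Entropy extension. \emph{Funct. Anal. Appl.}, 40:298--303, 2006.

\bibitem{LM} G.~Lugosi and S.~Mendelson. Risk minimization by median-of-means tournaments. \emph{J. Eur. Math. Soc.}, 22:925--965, 2020.

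\bibitem{Men} S.~Mendelson. ``Local'' vs.\ ``global'' parameters---breaking the Gaussian complexity barrier. \emph{Ann. Statist.}, 45:1835--1862, 2017.

\bibitem{MV} S.~Mendelson and R.~Vershynin. Entropy and the combinatorial dimension. \emph{Invent. Math.}, 152:37--55, 2003.

\bibitem{MVZ} J.~Mourtada, T.~Va\v{s}kevi\v{c}ius and N.~Zhivotovskiy. Distribution-free robust linear regression. \emph{Math. Stat. Learn.}, 4:253--292, 2021.

\bibitem{Ney} M.~Neykov. On the minimax rate of the Gaussian sequence model under bounded convex constraints. \emph{IEEE Trans. Inform. Theory}, 69:1244--1260, 2023.

\bibitem{PN} A.~Prasadan and M.~Neykov. Characterizing the minimax rate of nonparametric regression under bounded star-shaped constraints. \emph{Electron. J. Stat.}, 2025.

\bibitem{RST} A.~Rakhlin, K.~Sridharan and A.~B. Tsybakov. Empirical entropy, minimax regret and minimax risk. \emph{Bernoulli}, 23:789--824, 2017.

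\bibitem{RS} C.~A. Rogers and G.~C. Shephard. The difference body of a convex body. \emph{Arch. Math.}, 8:220--233, 1957.

\bibitem{RV} M.~Rudelson and R.~Vershynin. Combinatorics of random processes and sections of convex bodies. \emph{Ann. of Math.}, 164:603--648, 2006.

\bibitem{TLSJ} A.~Tajdini, J.~C.~H. Lee, J.~Scarlett and K.~Jamieson. Optimal linear regression without a variance. arXiv:2611.27983, 2026.

\bibitem{Tal} M.~Talagrand. Vapnik--Chervonenkis type conditions and uniform Donsker classes of functions. \emph{Ann. Probab.}, 31:1565--1582, 2003.

\bibitem{Tsy} A.~B. Tsybakov. \emph{Introduction to Nonparametric Estimation}. Springer, 2009.

\bibitem{Ver} R.~Vershynin. Integer cells in convex sets. \emph{Adv. Math.}, 197:248--273, 2005.

\end{thebibliography}

\end{document}
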